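\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\alph{enumi})}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}

\begin{document}

\begin{center}
{\Large\bf Nash's theorem for semidefinite metrics\footnote{AMS subject classification: 53C42. Secondary 57R45, 58K05, 26E10. Keywords: isometric realization, singular metric, first fundamental form, coherent tangent bundle, sums of squares.}}
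\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We give a necessary and sufficient condition for a smooth positive semidefinite metric on a closed manifold to be induced by a smooth map to a Euclidean space. Near each class of points at mutual distance zero, the metric must be induced modulo the fourth power of its determinant. For metrics of corank one and finite type, the only obstruction is the existence of a Levi-Civita connection. For analytic metrics with isolated degenerate points, and for analytic surfaces without null arcs, it suffices to solve the problem in formal power series at each point.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A smooth map $u:M\to\R^N$ pulls the Euclidean metric $e$ back to the form $u^*e=\sum du_i^2$. This form is positive semidefinite, and it degenerates exactly where $u$ fails to be an immersion. By the theorem of Nash \cite{Nash}, every positive \emph{definite} form is obtained in this way. So the intrinsic geometry of immersed submanifolds is precisely Riemannian geometry. For singular objects, such as folds, wave fronts, cross caps and branched surfaces, the corresponding question is the \emph{isometric realization problem}: which semidefinite metrics are of the form $u^*e$? This is the subject of the present article.

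Unlike the definite case, the problem has obstructions of several kinds. If $E\,dx^2+\lambda\,dy^2=u^*e$, then
\begin{equation}\label{eq:obstruction}
\lambda=|\p_yu|^2,\qquad \p_yE=-2\,\p_x^2u\cdot\p_yu .
\end{equation}
The first identity forces $\lambda$ to be a sum of squares of smooth functions. The second forces $\p_yE=O(\sqrt\lambda)$. There are global obstructions too, since $u$ must be constant along every curve of length zero.

All these obstructions disappear when the target is allowed to be indefinite (\cite{Greene}, \cite{GR}). For Euclidean targets, the problem has been studied mainly for germs of surfaces in $\R^3$. Kossowski \cite{Kossowski} realized a class of generic real analytic singular metrics as wave fronts, and Honda, Naokawa, Umehara and Yamada \cite{HNUY2} extended his theorem. The metrics modelled on fronts and on cross caps were singled out in \cite{HHNSUY}, under the names Kossowski metrics and Whitney metrics. Whitney metrics were realized by formal power series in \cite{HNUY1}. In any dimension, Saji, Umehara and Yamada \cite{SUY} described the intrinsic structure of a front by a coherent tangent bundle. They realized it as a hypersurface when a solution of the Gauss and Codazzi equations is also given.

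These results are local and analytic, or formal, or they presuppose extrinsic data. To our knowledge, no global smooth counterpart of Nash's theorem was available, even for Whitney metrics. The standard proofs (\cite{Nash}, \cite{Gromov}) perturb free maps. A free map is an immersion, so these proofs break down at the degenerate points.

\subsection*{Methods and results}

Let $g$ be a smooth positive semidefinite metric on a closed connected manifold $M$. We call $g$ \emph{induced} if $g=u^*e$ for a smooth map $u$ to some $\R^N$. Let $\delta$ be the determinant of $g$ with respect to an auxiliary Riemannian metric, and put $Z=\{\delta=0\}$. The $g$-length of paths defines a pseudo-distance on $M$. The sets of points at mutual distance zero are the \emph{null classes}. Our first result localizes the problem, with no assumption on the rank of $g$.

\medskip\noindent\textbf{Theorem A} \textit{The metric $g$ is induced if and only if it is induced in a neighbourhood of each null class.}
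\medskip

Ordinary partitions of unity are of no use here, because their differentials need not vanish on the kernel of $g$. We build cut-off functions from the local realizations themselves. A lemma of Sard type shows that there are enough of them. Next, we show that an approximate local solution suffices.

\medskip\noindent\textbf{Theorem B} \textit{The metric $g$ is induced if and only if, near each null class contained in $Z$, there are a smooth map $u$ to a Euclidean space and a smooth symmetric tensor $\eta$ such that}
\[
g=u^*e+\delta^4\eta .
\]
\textit{In particular, a real analytic metric with finitely many degenerate points is induced if and only if its Taylor series at each of them is a finite sum $\sum d\hat u_i^2$, with real formal power series $\hat u_i$.}
\medskip

The statement is in the spirit of Tougeron's implicit function theorem \cite{Tougeron}. We first improve the approximation by an algebraic iteration. The remaining error descends through a map which collapses $Z$ to the vertex of a cone. On the target of this map it is a small perturbation of a \emph{definite} metric, so the classical theorem of Nash applies.

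When $\dim\ker g\le1$, there is an explicit criterion. We say that $g$ has \emph{finite type} if $g(\dot\gamma,\dot\gamma)$ has no zero of infinite order along any regular smooth curve $\gamma$.

\medskip\noindent\textbf{Theorem C} \textit{Suppose that $g$ has corank at most one and finite type. Then $g$ is induced if and only if, near each point, it has a presentation with a Levi-Civita connection.}
\medskip

Presentations are defined in \S\ref{sec:presentations}. In suitable coordinates, the condition says that the obstructions \eqref{eq:obstruction} are the only ones. It follows that every Whitney metric, and every Kossowski metric of finite type, on a closed surface is induced (\S\ref{sec:fronts}).

Last, for analytic surfaces we allow the metric to vanish at points of its degenerate curves. A \emph{null arc} is a non-constant smooth curve of length zero.

\medskip\noindent\textbf{Theorem D} \textit{A real analytic semidefinite metric without null arcs on a closed surface is induced by a smooth map if and only if its Taylor series at every point is a finite sum $\sum d\hat u_i^2$.}
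\medskip

Let us state the limits of these results. Theorem B gives no simplification in the interior of $Z$. In dimension at least three, we do not obtain a pointwise criterion at non-isolated degenerate points of higher corank. We also do not address realization in a prescribed target such as $\R^3$. In fact, even for germs, $N$ cannot be bounded in terms of the dimension (\S\ref{sec:squares}).

\medskip\noindent\textbf{Notation:} We put $n=\dim M$. Smooth means $C^\infty$, and a function is \emph{flat} on a set if all its derivatives, including the one of order zero, vanish there. Products of $1$-forms are symmetric: $\omega\omega'=\frac12(\omega\otimes\omega'+\omega'\otimes\omega)$. We write $\cS(V)$ for the smooth symmetric $2$-tensors on an open set $V$. For Borel's lemma with parameters, the preparation theorem and the \L ojasiewicz inequality, we refer to \cite{Malgrange}.

\section{Induced metrics}

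This section collects the operations which preserve induced tensors, and the elementary properties of null classes.

\subsection{Components of a metric}

A tensor $h\in\cS(V)$ is \emph{induced on $V$} if $h=u^*e$ for a smooth map $u:V\to\R^N$. Sums, non-negative constant multiples and pull-backs of induced tensors are induced. We use Nash's theorem in the following form.

\begin{thm}[\cite{Nash}]\label{thm:Nash}
Every smooth Riemannian metric $H$ on a manifold, compact or not, is induced. Consequently $F^*H$ is induced for every smooth map $F$ into that manifold.
\end{thm}

The next lemma is Nash's spiral construction (cf.\ \cite{GR}).

\begin{lemma}\label{lem:spiral}
Let $\phi\in C^\infty(V)$, and let $h$ be induced near the support of $\phi$. Then $\phi^2h+\eps\,d\phi^2$ is induced on $V$ for every $\eps>0$.
\end{lemma}
\begin{proof}
Write $h=\sum_{j=1}^Ndu_j^2$ and put $r=\sqrt{\eps/N}$. The map $(r\phi\exp(iu_j/r))_j$ to $\mathbb C^N$, extended by zero, induces the required tensor.
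\end{proof}

\begin{definition}
A function $f\in C^\infty(V)$ is a \emph{component} of $g$ on $V$ if $g-\eps\,df^2$ is induced on $V$ for some $\eps>0$. The same then holds for all smaller $\eps$.
\end{definition}

\begin{lemma}\label{lem:components}
Let $f_1,\dots,f_k$ be bounded components on $V$.
\begin{enumerate}
\item The tensor $g-\eps\sum df_j^2$ is induced on $V$ for small $\eps>0$.
\item For every $\beta\in C^\infty(\R^k)$, the function $\beta(f_1,\dots,f_k)$ is a component on $V$.
\item If $\phi$ is a component on $V$ and $|\phi|\le\frac12$, then $(1-\phi^2)g-\eps\,d\phi^2$ is induced on $V$ for small $\eps>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a), take the average of induced tensors $g-k\eps\,df_j^2$.

For b), note that $\eps e-\eps'd\beta^2$ is Riemannian on a ball containing the image of $(f_1,\dots,f_k)$, if $\eps'$ is small. Add its pull-back to the tensor in a).

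For c), write $g=v^*e+\eps_0\,d\phi^2$. The tensor in question is the pull-back by $(v,\phi)$ of $(1-t^2)(e+\eps_0\,dt^2)-\eps\,dt^2$. This is Riemannian on $\R^N\times(-\frac34,\frac34)$ for small $\eps$.
\end{proof}

\subsection{Null classes}\label{sec:null}

Let $d_g(p,q)$ be the infimum of the $g$-lengths of piecewise smooth paths from $p$ to $q$. It is a continuous pseudo-distance. The null class of $p$ is $C_p=\{q:d_g(p,q)=0\}$. A union of null classes is called \emph{saturated}. We note the following facts.
\begin{enumerate}
\item The balls $\{d_g(p,\cdot)<r\}$ are open, saturated and path connected. Since $M$ is compact, their closures form a neighbourhood basis of $C_p$.
\item The class $C_p$ is the decreasing intersection of these closures, so it is compact and connected.
\item If $p\notin Z$, then $C_p=\{p\}$. Hence every other class lies in $Z$.
\end{enumerate}

\section{From local to global realizations}

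Here we prove Theorem A. The main step is to find components with prescribed support.

\subsection{Cut-off functions}

The proof of the following lemma adapts the argument of Morse \cite{Morse} for critical values.

\begin{lemma}\label{lem:Sard}
Suppose that $g=u^*e$ on $V$. Let $p\in M$ and $\rho=d_g(p,\cdot)$. Then $\rho(u^{-1}(c))\subset\R$ has measure zero for every $c\in\R^N$.
\end{lemma}
\begin{proof}
We show by induction on $k$ that $\rho(S\cap u^{-1}(c))$ has measure zero for every $k$-dimensional submanifold $S\subset V$. For $k=0$ this set is countable. For $k>0$ we may assume that $S$ is a coordinate domain.

Consider a point of $S\cap u^{-1}(c)$ at which $(u-c)|_S$ is not flat. Some derivative $\p^\alpha(u_j-c_j)$ along $S$, possibly of order zero, vanishes there and has non-zero differential. So these points lie in countably many submanifolds of dimension $k-1$, to which the induction hypothesis applies.

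It remains to treat the flat points in a compact coordinate cube. If $x$ is such a point and $x'$ is in the cube, Taylor's formula shows that the segment from $x$ to $x'$ has $g$-length at most $C|x-x'|^{k+1}$. The same bound holds for $|\rho(x)-\rho(x')|$. Subdivide the cube into $L^k$ equal cubes. The image of the flat points then has measure $O(L^kL^{-k-1})$, and we let $L\to\infty$.
\end{proof}

\begin{lemma}\label{lem:bump}
Suppose that $g$ is induced on $V$. Let $K\subset W\subset V$, with $K$ compact and $W$ open and saturated. Then there is a component $\phi$ on $V$, with compact support in $W$, such that $0\le\phi\le\frac12$ and $\phi=\frac12$ near $K$.
\end{lemma}
\begin{proof}
Write $g=u^*e$, fix $p\in K$ and put $\rho=d_g(p,\cdot)$. By Lemma \ref{lem:Sard} there is $s>0$ such that $\{\rho\le s\}\subset W$ and $u(p)$ is not in the compact set $u(\{\rho=s\})$. Choose $\beta\in C_c^\infty(\R^N)$, with support disjoint from that set, such that $\beta\ge0$ and $\beta(u(p))>0$.

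Put $\chi=\beta\circ u$ on $\{\rho<s\}$ and $\chi=0$ elsewhere. Near each point of $V$, either $\chi=\beta\circ u$ or $\chi=0$. In both cases,
\[
g-\eps\,d\chi^2=(u,\chi)^*\big(e-\eps\,d\beta^2+\eps(dt-d\beta)^2\big).
\]
The tensor in parentheses is Riemannian on $\R^N\times\R$ for small $\eps$. So $\chi$ is a non-negative component, compactly supported in $W$ and positive at $p$. A finite sum of such functions is positive on $K$. Compose this sum with a suitable function of one variable and apply Lemma \ref{lem:components} b).
\end{proof}

\subsection{Proof of Theorem A}

Only sufficiency needs a proof. By \S\ref{sec:null}, we can cover $M$ by finitely many saturated open sets $V_i$ on which $g$ is induced. Lemma \ref{lem:bump} gives components $\chi_i$ on $V_i$, with compact supports $K_i\subset V_i$, such that $\sum\chi_i^2>0$ on $M$.

We claim that every $\chi_j$ is a component on a neighbourhood of every $K_i$. Choose $\eps'>0$ such that $g-\eps'd\chi_j^2$ is induced on $V_j$. Let $\phi$ be given by Lemma \ref{lem:bump} for $K_i\cap K_j\subset V_i\cap V_j\subset V_i$. For small $\eps$, both brackets in
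\[
\big[(1-\phi^2)g-\eps\,d\phi^2\big]+\big[\phi^2(g-\eps'd\chi_j^2)+\eps\,d\phi^2\big]=g-\eps'\phi^2d\chi_j^2
\]
are induced on $V_i$, by Lemmas \ref{lem:components} c) and \ref{lem:spiral}. Near $K_i$ the right-hand side equals $g-\frac14\eps'd\chi_j^2$. This proves the claim.

Now put $\phi_j=\chi_j(\sum_l\chi_l^2)^{-1/2}$. By Lemma \ref{lem:components} a) and b), there is $\eps>0$ such that $h=g-\eps\sum_jd\phi_j^2$ is induced near each $K_i$. Since $\sum\phi_i^2=1$, we have
\[
g=\sum_i\big(\phi_i^2h+\eps\,d\phi_i^2\big).
\]
Each term is induced on $M$ by Lemma \ref{lem:spiral}. \qed

\section{Realization modulo the determinant}

In this section we prove Theorem B. We first make the error infinitely small, and then remove it.

\subsection{The Jacobian ideal}\label{sec:Jacobian}

Fix finitely many vector fields $X_j$ which span $TM$ at every point. Given $u:V\to\R^N$, let $\cJ\subset C^\infty(V)$ be the ideal generated by the functions
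\[
(du_{i_1}\wedge\dots\wedge du_{i_n})(X_{j_1},\dots,X_{j_n}).
\]
Denote them by $\Delta_1,\dots,\Delta_q$. We need two properties.
\begin{enumerate}
\item By the Cauchy--Binet formula, $\det(u^*e)$ is a positive smooth multiple of $\sum\Delta_l^2$.
\item For every $1$-form $\omega$, the form $\Delta_l\,\omega$ belongs to the module generated by $du_1,\dots,du_N$. To see this, contract the identity $\omega\wedge du_{i_1}\wedge\dots\wedge du_{i_n}=0$ with $X_{j_1},\dots,X_{j_n}$.
\end{enumerate}

\begin{lemma}\label{lem:formal}
For every $\eta\in\cJ^7\cS(V)$, there is a smooth map $v$ from $V$ to a Euclidean space such that $u^*e+\eta-v^*e\in\cJ^k\cS(V)$ for all $k$.
\end{lemma}
\begin{proof}
Let $f_\alpha$ run through the functions $u_i$ and $u_i\pm u_j$ ($i<j$), divided by $\sqrt{2N-1}$. Then $\sum df_\alpha^2=u^*e$, and every $du_i\,du_j$ is a linear combination of the $df_\alpha^2$. By property b),
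\begin{equation}\label{eq:span}
\cJ^k\cS(V)\subset\sum_\alpha\cJ^{k-2}\,df_\alpha^2\qquad(k\ge2).
\end{equation}
For real functions $a=(a_\alpha)$, the map $v=((1+a_\alpha)\exp(if_\alpha))_\alpha$ induces $u^*e+Q(a)$, where
\[
Q(a)=\sum_\alpha\big((2a_\alpha+a_\alpha^2)\,df_\alpha^2+da_\alpha^2\big).
\]

We construct $a^{(k)}$, for $k\ge7$, with entries in $\cJ^5$ and with $\eta-Q(a^{(k)})\in\cJ^k\cS(V)$. Start with $a^{(7)}=0$. Given $a=a^{(k)}$, use \eqref{eq:span} to write $\eta-Q(a)=2\sum c_\alpha df_\alpha^2$ with $c_\alpha\in\cJ^{k-2}$. Then
\[
\eta-Q(a+c)=-\sum_\alpha\big((2a_\alpha+c_\alpha)c_\alpha\,df_\alpha^2+d(2a_\alpha+c_\alpha)\,dc_\alpha\big).
\]
Differentiation lowers the power of $\cJ$ by at most one. So the right-hand side has coefficients in $\cJ^4\cJ^{k-3}=\cJ^{k+1}$, and we put $a^{(k+1)}=a+c$.

Write $a^{(k+1)}-a^{(k)}=P_k(x,\Delta(x))$, where $P_k(x,t)$ is a homogeneous polynomial of degree $k-2$ in $t\in\R^q$ with smooth coefficients. By Borel's lemma, $\sum_kP_k$ is the Taylor series along $t=0$ of a smooth map $P$ on $V\times\R^q$. Put $a=P(x,\Delta(x))$. Taylor's formula shows that $a-a^{(k)}$ has entries in $\cJ^{k-2}$. Therefore $\eta-Q(a)\in\cJ^{k-3}\cS(V)$ for every $k\ge7$.
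\end{proof}

\subsection{Collapsing the degenerate set}

Fix an embedding $\iota$ of $M$ into the unit sphere of some $\R^m$, and put
\[
\psi=\delta^3,\qquad\Psi=\psi\,\iota:M\to\R^m .
\]
Then $\Psi(Z)\subset\{0\}$ and
\begin{equation}\label{eq:cone}
\Psi^*e=d\psi^2+\psi^2\iota^*e\in\delta^4\cS(M).
\end{equation}

\begin{lemma}\label{lem:descent}
Let $\zeta\in\cS(M)$. Suppose that $\zeta$ and all its derivatives are $O(\psi^k)$ for every $k$. Then $\zeta=\Psi^*H$ for some $H\in\cS(\R^m)$ which is flat at the origin.
\end{lemma}
\begin{proof}
A tubular neighbourhood of $\iota(M)$ in the sphere gives an open cone in $\R^m\setminus\{0\}$ and a map $\pi$ from this cone to $M$. The map $\pi$ is homogeneous of degree zero, and $\pi\circ\iota=\mathrm{id}$. Let $\kappa$ be a smooth function on $\R^m\setminus\{0\}$, homogeneous of degree zero, supported in the cone and equal to $1$ on $\iota(M)$. Take $\sigma\in C_c^\infty(\frac12,2)$ with $\sigma(1)=1$. Put
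\[
H=\kappa(z)\,\sigma\Big(\frac{|z|}{\psi(\pi z)}\Big)\,\pi^*\zeta
\]
where this makes sense, and $H=0$ elsewhere.

The tensor $H$ is smooth off the origin. Where it is non-zero, $\psi(\pi z)$ is comparable to $|z|$. Each derivative of $H$ is therefore bounded by a fixed negative power of $|z|$ times finitely many derivatives of $\zeta$ at $\pi z$. The latter are $O(|z|^k)$ for every $k$. So $H$ is smooth and flat at the origin.

On $M\setminus Z$ we have $\pi\circ\Psi=\mathrm{id}$ and $|\Psi|=\psi$, so $\Psi^*H=\zeta$. On $Z$ both sides vanish.
\end{proof}

\begin{prop}\label{prop:local}
Suppose that $g-u^*e\in\delta^4\cS(V)$. Then $g$ is induced near every compact set $K\subset V\cap Z$.
\end{prop}
\begin{proof}
We have $\det(u^*e)=\delta(1+\delta^3c)$ with $c$ smooth. Shrink $V$ around $K$ so that $1+\delta^3c>0$. By property a) of \S\ref{sec:Jacobian}, we have $\delta\in\cJ^2$, and locally $\Delta_l=O(\delta^{1/2})$.

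By \eqref{eq:cone}, the tensor $g-u^*e-\Psi^*e$ lies in $\cJ^8\cS(V)$. Lemma \ref{lem:formal} gives a map $v$ such that
\[
\zeta=g-\Psi^*e-v^*e\in\bigcap_k\cJ^k\cS(V).
\]
Multiply $\zeta$ by a function in $C_c^\infty(V)$ equal to $1$ near $K$. The product satisfies the hypothesis of Lemma \ref{lem:descent}. Hence, near $K$,
\[
g=v^*e+\Psi^*(e+H).
\]
Since $e+H$ is Riemannian near the origin and $\Psi$ vanishes on $K$, Theorem \ref{thm:Nash} completes the proof.
\end{proof}

\begin{cor}\label{cor:analytic}
Suppose that $g$ is real analytic and that $g-u^*e$ is flat on $V\cap Z$. Then $g$ is induced near every compact subset of $V\cap Z$.
\end{cor}
\begin{proof}
Locally, the \L ojasiewicz inequality bounds $\delta$ from below by a constant times a power of the Riemannian distance to $Z$. So $\delta^{-4}(g-u^*e)$, extended by zero on $Z$, is smooth.
\end{proof}

\begin{proof}[Proof of Theorem B]
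The condition is clearly necessary. If it holds, then $g$ is induced near the null classes in $Z$ by Proposition \ref{prop:local}, and near the others by Theorem \ref{thm:Nash}. So Theorem A applies.

If $Z$ is finite, the null classes are points, since they are connected. Borel's lemma turns a formal solution at $p\in Z$ into a smooth map $u$ with $g-u^*e$ flat at $p$. For analytic $g$, we conclude by Corollary \ref{cor:analytic} and Theorem A.
\end{proof}

\section{Metrics of corank one}

We now turn to Theorem C. Locally, we express $g$ through generators of a suitable algebra of functions. A formal solution of an evolution equation will ensure that the coefficients are positive definite.

\subsection{Presentations and Levi-Civita connections}\label{sec:presentations}

\begin{definition}
A \emph{presentation} of $g$ over $V$ is a Euclidean vector bundle $B\to V$, of any rank, with a bundle map $\theta:TV\to B$ such that $g(X,Y)=\langle\theta X,\theta Y\rangle$. A \emph{Levi-Civita connection} for it is a metric connection $D$ on $B$ such that
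\[
D_X\theta Y-D_Y\theta X=\theta[X,Y].
\]
\end{definition}

The transpose of $\theta$ presents a module of $1$-forms. This is the cotangent version of the local presentations of modules of vector fields in \cite{AK}. When $B$ has rank $n$, the triple $(B,\theta,D)$ is a coherent tangent bundle in the sense of \cite{SUY}.

Suppose that $\ker g_p$ is a line. Choose a function $y$, vanishing at $p$, whose differential is non-zero on this line. Near $p$, the metric is definite on the level sets of $y$. So there is a unique smooth vector field $Y$ with $Yy=1$ which is $g$-orthogonal to them. Its flow gives \emph{adapted coordinates} $(x,y)\in\R^{n-1}\times\R$, centred at $p$, in which
\begin{equation}\label{eq:adapted}
g=\sum g_{ij}\,dx_idx_j+\lambda\,dy^2,\qquad(g_{ij})>0,\quad\lambda\ge0 .
\end{equation}
If $g$ is analytic, these coordinates can be chosen analytic. By \eqref{eq:adapted}, a regular curve along which $g(\dot\gamma,\dot\gamma)$ is flat at $p$ has infinite order contact with the $y$-axis. So finite type at $p$ means that $\lambda(0,y)$ is not flat at $y=0$.

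\begin{lemma}\label{lem:point}
If $g$ has corank one and finite type at $p$, then $C_p=\{p\}$.
\end{lemma}
\begin{proof}
For every small $r>0$ there is $r'\in(0,r)$ such that $\lambda>0$ on the two slabs $\{|x|\le r',\ r/2\le|y|\le r\}$. A path from $p$ which leaves the box $\{|x|\le r',\ |y|\le r\}$ either reaches $|x|=r'$ or crosses a slab. In both cases, \eqref{eq:adapted} bounds its length from below by a positive constant.
\end{proof}

The following statement contains Theorem C.

\begin{thm}\label{thm:corank}
Let $g$ have corank at most one and finite type. The following are equivalent.
\begin{enumerate}
\item The metric $g$ is induced on $M$.
\item Near each point, $g$ has a presentation with a Levi-Civita connection.
\item In adapted coordinates at each point of $Z$, there are smooth germs $b_1,\dots,b_m$ such that $\lambda=\sum b_a^2$ and every $\p_yg_{ij}$ belongs to the ideal $(b_1,\dots,b_m)$.
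\end{enumerate}
\end{thm}

\subsection{An algebra of germs}

In this subsection and the next, we work with germs at the origin of adapted coordinates. We assume finite type and condition c), and write $\p_i=\p/\p x_i$. After reordering, $b_1(0,y)$ is not flat. Put
\[
I=(b_1,\dots,b_m),\qquad\cA=\{f:\p_yf\in I\},\qquad\fn=\{f\in\cA:f(0)=0\}.
\]
The algebra $\cA$ is closed under composition with smooth functions. Its ideal $\fn$ contains the $x_i$ and $w=\int_0^yb_1$. Here and below, integration is in the last variable.

Let $\cB$ be the ring of smooth functions of $(x,w)$. The map $(x,y)\mapsto(x,w)$ is finite and has corank one. We use Ishikawa's finiteness theorem for its ramification module.

\begin{thm}[\cite{Ishikawa1}, \cite{Ishikawa2}]\label{thm:Ishikawa}
Let $w(x,y)$ be a smooth germ with $w(0)=0$ such that $w(0,y)$ is not flat. Then $\cA_0=\{f:\p_yf\in(\p_yw)\}$ is a finitely generated module over the ring of smooth functions of $(x,w)$.
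\end{thm}

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item There are $F_1,\dots,F_L\in\fn$ such that every element of $\cA$ is a smooth function of $F=(F_1,\dots,F_L)$.
\item If $h$ is flat on $\{y=0\}$, then $\int_0^yb_ah\in\fn^2$ for every $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) The map $f\mapsto\p_yf$ induces an isomorphism of $\cB$-modules $\cA/\cA_0\to I/(b_1)$. By the preparation theorem, $I$ is finitely generated over $\cB$. By Theorem \ref{thm:Ishikawa}, so is $\cA$. Take for $F$ the functions $x_i$ and $w$, together with a system of generators from which the constant terms have been removed.

b) First observe that, if $k$ vanishes on $\{x=0\}$, then $k=\sum x_ik_i$ and
\begin{equation}\label{eq:Hadamard}
\int_0^yb_ck=\sum_ix_i\int_0^yb_ck_i\in\fn^2\qquad(1\le c\le m).
\end{equation}
Let $f=\int_0^yb_ah$, and let a bar denote restriction to $x=0$. The germs $\bar h$ and $\bar f$ are flat, while $\bar w$ is not. So $\alpha=\bar h/\bar w$ and $\beta=-\bar f/\bar w^2$ are smooth functions of $y$. Put $v=\int_0^y(b_a\alpha+b_1\beta)\in\fn$. Differentiating $\bar f/\bar w$ shows that $\bar v=\bar f/\bar w$. Now
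\[
\p_y(f-wv)=b_a(h-w\alpha)-b_1(v+w\beta),
\]
and both parentheses on the right vanish on $\{x=0\}$. Since $f-wv$ vanishes on $\{y=0\}$, it lies in $\fn^2$ by \eqref{eq:Hadamard}. Hence $f\in\fn^2$.
\end{proof}

\subsection{The local realization}

\begin{prop}\label{prop:corank}
A germ of corank one and finite type which satisfies condition c) of Theorem \ref{thm:corank} is induced.
\end{prop}
\begin{proof}
Take $F$ as in Lemma \ref{lem:algebra}, and write $\p_yF=\sum b_a\mu_a$ with smooth $\R^L$-valued germs $\mu_a$. Put $g'=g-\eps F^*e$ and
\begin{gather*}
G_{ij}=g_{ij}-\eps\,\p_iF\cdot\p_jF,\qquad G_{ia}=-\eps\,\p_iF\cdot\mu_a,\\
(G_{ac})=\mathrm{Id}-\eps(\mu_a\cdot\mu_c).
\end{gather*}
Here $i,j$ refer to the coordinates $x$, and $a,c$ to the generators of $I$. Then
\[
g'_{ij}=G_{ij},\qquad g'_{iy}=\sum_aG_{ia}b_a,\qquad g'_{yy}=\sum_{a,c}G_{ac}b_ab_c .
\]
Fix $\eps>0$ so small that the symmetric block matrix $G(0)$ is positive definite. Choose a basis $\xi_i,\nu_a^0$ of $\R^{n-1+m}$ with Gram matrix $G(0)$.

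Consider the equations
\[
P_i\cdot\nu_a=G_{ia}(x,y),\qquad\nu_a\cdot\nu_c=G_{ac}(x,y)\quad(a\le c).
\]
At $(x,y,P,\nu)=(0,0,\xi,\nu^0)$ they hold, and their differential in $\nu$ is surjective. So they have a smooth local solution $\nu_a=\cV_a(x,y,P)$. The Cauchy problem
\[
\p_y\tilde X=\sum_ab_a\cV_a(x,y,\p_x\tilde X),\qquad\tilde X(x,0)=\sum_ix_i\xi_i
\]
determines the Taylor series of $\tilde X$ in $y$ recursively. By Borel's lemma, there is a smooth $\tilde X$ with this initial value which solves the equation up to a term flat on $\{y=0\}$. Put
\[
\nu_a=\cV_a(x,y,\p_x\tilde X),\qquad X=\sum_ix_i\xi_i+\int_0^y\sum_ab_a\nu_a .
\]
The entries of $X$ lie in $\cA$, and $X-\tilde X$ is flat on $\{y=0\}$. Moreover,
\[
|\p_yX|^2=g'_{yy},\qquad g'_{iy}-\p_iX\cdot\p_yX=\sum_ab_ah_{ia},
\]
where $h_{ia}=\p_i(\tilde X-X)\cdot\nu_a$ is flat on $\{y=0\}$. By Lemma \ref{lem:algebra} b), the germs $\phi_i=\int_0^y\sum_ab_ah_{ia}$ lie in $\fn^2$. We have matched all the coefficients which involve $dy$, so
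\begin{equation}\label{eq:decomposition}
g=X^*e+\eps F^*e+2\sum_idx_i\,d\phi_i+\sum_{i,j}r_{ij}\,dx_idx_j
\end{equation}
with a symmetric matrix $(r_{ij})$. The choice of the $\xi_i$ gives $r_{ij}(0)=0$.

We claim that $r_{ij}\in\cA$. For a symmetric tensor $T$, put
\[
\Gamma_{ij}(T)=\p_yT_{ij}-\p_iT_{jy}-\p_jT_{iy}.
\]
Direct calculation gives
\[
\Gamma_{ij}(df\,dk)=-\p_i\p_jf\,\p_yk-\p_yf\,\p_i\p_jk ,
\]
which lies in $I$ whenever $f,k\in\cA$. Also $\Gamma_{ij}(g)=\p_yg_{ij}\in I$ by hypothesis. Applying $\Gamma_{ij}$ to \eqref{eq:decomposition}, we obtain $\p_yr_{ij}\in I$, as claimed.

Thus $x_i$, $\phi_i$ and $r_{ij}$ are smooth functions of $F$, vanishing at the origin. Since $\phi_i\in\fn^2$, the function representing $\phi_i$ can be chosen with zero differential at the origin. So \eqref{eq:decomposition} takes the form $g=X^*e+F^*H$ with $H(0)=\eps e$. We conclude by Theorem \ref{thm:Nash}.
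\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:corank}]
If $g=u^*e$, then $\theta=du$ and the trivial connection satisfy b).

Assume b). In adapted coordinates put $\theta_i=\theta(\p_i)$ and $\theta_y=\theta(\p_y)$. Then $\lambda=|\theta_y|^2$, $\langle\theta_i,\theta_y\rangle=0$ and $D_y\theta_i=D_i\theta_y$. It follows that
\[
\p_yg_{ij}=-\langle\theta_y,D_i\theta_j+D_j\theta_i\rangle .
\]
So c) holds, with $b_a$ the entries of $\theta_y$ in an orthonormal frame.

Finally, assume c). The metric is induced near every point, by Proposition \ref{prop:corank} and Theorem \ref{thm:Nash}. The null classes are points by Lemma \ref{lem:point}. Theorem A gives a).
\end{proof}

\section{Analytic surfaces}

In this section $n=2$, and $g$ is analytic without null arcs. Then $\delta$ does not vanish identically. Otherwise, we could integrate a non-zero vector field in $\ker g$ on an open set where the rank is constant. So $Z$ is a finite union of points and analytic arcs. We prove Theorem D by extending a formal solution at a point along these arcs.

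\begin{prop}\label{prop:surface}
If the Taylor series of $g$ at $p\in Z$ is a finite sum $\sum d\hat u_i^2$, then $g$ is induced near $p$.
\end{prop}
\begin{proof}
By Borel's lemma, there is a smooth $u$ such that $g-u^*e$ is flat at $p$. Replacing $u$ by $(\exp(iu_j))_j$, we may assume that $|u|$ is constant. Near $p$, the set $Z\setminus\{p\}$ consists of finitely many half-branches. We will correct $u$ along each of them, so that $g-u^*e$ becomes flat on $Z$ near $p$. Corollary \ref{cor:analytic} then finishes the proof.

\emph{Step 1: series along a half-branch.} By Puiseux's theorem, in suitable analytic coordinates $z$ centred at $p$ the half-branch is $\gamma(s)=(s^k,\gamma_2(s))$, $0<s<\eps$, with $\gamma_2$ analytic at $0$. Introduce coordinates $(s,y)$ by $z=(s^k,\gamma_2(s)+y)$. Since $\gamma$ is not a null arc, $g_{ss}(s,0)$ is not identically zero. We shall decrease $\eps$ finitely many times.

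Let $\cM$ be the ring of functions $x^{-j}f(x)$, with $j\ge0$ and $f\in C^\infty[0,\eps)$. Let $\cN$ be its ideal of functions flat at $0$. The quotient $\cM/\cN$ is the field $\R((x))$. In this field a sum of squares vanishes only if every term does. An element of $\cM\setminus\cN$ becomes invertible after decreasing $\eps$.

Solve $\p s/\p y=-g_{sy}/g_{ss}$ by a formal series $s=x+\sum_{j\ge1}s_j(x)y^j$. The $s_j$ are analytic on a common interval $(0,\eps)$ and meromorphic at $0$. By Taylor's formula, this substitution defines an automorphism of $\cM[[y]]$ which preserves $\cN[[y]]$. The expansion of $g$ along the half-branch becomes
\[
g=E\,dx^2+y^{2m}\mu\,dy^2
\]
for some integer $m$. Here $E$ and $\mu$ are series in $y$ with meromorphic coefficients and non-zero constant terms. We have used that $\delta$ is analytic, non-negative and not identically zero. The expansion of $u$ has entries in $\cM[[y]]$, and $u^*e\equiv g$, where $\equiv$ denotes congruence modulo $\cN[[y]]$.

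\emph{Step 2: the equations.} Since $|u_y|^2\equiv y^{2m}\mu$, we have $u_y\equiv y^m\nu^0$ for some series $\nu^0$. Next, $E_y\equiv-2u_{xx}\cdot u_y$, as in \eqref{eq:obstruction}. A meromorphic function in $\cN$ is zero, so $E_y=-2y^mc$ exactly, for some series $c$. Thus $(v,\nu)=(u,\nu^0)$ solves the system
\begin{equation}\label{eq:system}
v_y=y^m\nu,\qquad v_x\cdot\nu=0,\qquad v_{xx}\cdot\nu=c,\qquad\nu\cdot\nu=\mu
\end{equation}
modulo $\cN[[y]]$.

At $y=0$, the vectors $u_x,\nu^0,u_{xx}$ are linearly independent over $\R((x))$. Indeed, the first two are orthogonal and have non-zero squared norms $E$ and $\mu$. Since $|u|$ is constant, both are orthogonal to $u$, while $u\cdot u_{xx}\equiv-E$.

\emph{Step 3: an exact formal solution.} On $y=0$ put
\[
v=u(p)+\int_0^x\big(E/|u_x|^2\big)^{1/2}u_x\,dx .
\]
The square root lies in $1+\cN$. So $v\equiv u$ and $|v_x|^2=E$ on $y=0$.

Now we choose $\nu$ on $y=0$. The second and third equations of \eqref{eq:system} determine its projection onto the span of $v_x$ and $v_{xx}$. For the orthogonal part, take that of $\nu^0$, multiplied by the factor in $1+\cN$ which gives $\nu\cdot\nu=\mu$. The independence in Step 2 justifies both operations, and $\nu\equiv\nu^0$ on $y=0$. It also shows that the matrix with rows $v_x,v_{xx},2\nu$, at $y=0$, has a right inverse over $\cM$.

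Suppose that $v\equiv u$ and $\nu\equiv\nu^0$ have been found up to order $y^{j-1}$. The first equation of \eqref{eq:system} determines the coefficient of $y^j$ in $v$. The other three are then linear equations for the coefficient of $y^j$ in $\nu$, with the matrix above. The corresponding coefficient of $\nu^0$ solves them modulo $\cN$, and we correct it using the right inverse. This needs no further decrease of $\eps$.

We obtain a solution of \eqref{eq:system} with $v\equiv u$. It satisfies $\p_y|v_x|^2=-2v_{xx}\cdot v_y=E_y$. Hence $v^*e=g$ as formal series along the half-branch.

\emph{Step 4: extension.} Express $v-u$ in the coordinates $(s,y)$. Its coefficients lie in $\cN$, so they extend smoothly by zero to $s\le0$. Borel's construction gives a smooth function of $(s,y)$, vanishing for $s\le0$, with this expansion along $y=0$. Multiply it by $\kappa(y/s^K)$, where $\kappa\in C_c^\infty(-1,1)$ equals $1$ near $0$.

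The derivatives of $s$ and $y$ with respect to $z$ grow at most like powers of $1/s$. So the product, extended by zero, is a smooth function of $z$ which is flat at $p$. Distinct half-branches have finite order of contact. Thus, for large $K$, this function vanishes near the other half-branches. Adding to $u$ one such function for each half-branch gives the required map.
\end{proof}

\begin{proof}[Proof of Theorem D]
Necessity is clear. For sufficiency, by Proposition \ref{prop:surface} and Theorem A it is enough to show that the null classes are points. A larger class would be a non-trivial compact connected subset of $Z$, so it would contain an analytic arc. This arc is not null, so $g$ has corank one at one of its points. In analytic adapted coordinates at that point, the $y$-axis is not null either, so $g$ has finite type there. This contradicts Lemma \ref{lem:point}.
\end{proof}

\section{Examples}

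We first apply the theorems to some concrete classes of metrics. Then we show that several of the hypotheses cannot be dropped.

\subsection{Fronts and cross caps}\label{sec:fronts}

By Theorem C, the first fundamental form of a coherent tangent bundle on a closed manifold is induced whenever it has corank at most one and finite type.

Next, call $g$ \emph{admissible} if its Christoffel symbols of the first kind vanish whenever the last argument lies in $\ker g$ (cf.\ \cite{HHNSUY}). In adapted coordinates $d\lambda=0$ on $Z$, so admissibility means that $\p_yg_{ij}=0$ on $Z$.

\begin{cor}
Let $g$ have corank at most one and finite type. Suppose that $Z$ is locally a submanifold, and that the Hessian of $\delta$ is non-degenerate in the normal directions. Then $g$ is induced if and only if it is admissible.
\end{cor}
\begin{proof}
Condition c) of Theorem \ref{thm:corank} implies admissibility. Conversely, the Morse--Bott lemma gives $\lambda=\sum b_a^2$, where the $b_a$ generate the ideal of $Z$. So admissibility implies condition c).
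\end{proof}

On a surface, the admissible metrics with these non-degeneracy properties are the Kossowski metrics when $Z$ is a curve, and the Whitney metrics when $Z$ is discrete \cite{HHNSUY}. In the second case, finite type is automatic.

\subsection{Analytic surfaces of positive rank}

\begin{cor}
Let $g$ be a nowhere zero analytic metric without null arcs on a closed surface. Then $g$ is induced if and only if $(\p_yE)^2\le C\lambda$ near each point of $Z$, where $g=E\,dx^2+\lambda\,dy^2$ in analytic adapted coordinates. In particular, if $g$ is locally induced by $C^2$ maps, then it is globally induced by a smooth map.
\end{cor}
\begin{proof}
Necessity follows from \eqref{eq:obstruction}, which holds for $C^2$ maps. Conversely, a non-negative analytic germ in two variables is a sum of squares of analytic germs \cite{BR}. Applying this to $\lambda-(\p_yE)^2/C$ gives condition c) of Theorem \ref{thm:corank}.
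\end{proof}

\subsection{Sums of squares}\label{sec:squares}

Consider the germ $g=dx_1^2+dx_2^2+\lambda\,dy^2$, where $\lambda(x_1,x_2,y)$ is a non-negative homogeneous polynomial of positive degree with $\lambda(0,0,1)>0$. If $\lambda$ is a sum of squares of polynomials, then $g$ is induced by Proposition \ref{prop:corank}. Conversely, suppose that $g$ is induced by a map $u$ to $\R^N$. The lowest order terms of $\lambda=|\p_yu|^2$ then express $\lambda$ as a sum of $N$ squares of polynomials. This has two consequences.
\begin{enumerate}
\item There are ternary forms which are sums of squares but need arbitrarily many of them \cite{CDLR}. So $N$ is unbounded, already for three-dimensional polynomial germs.
\item By Hilbert's theorem \cite{Hilbert}, some non-negative ternary sextics are not sums of squares. The corresponding germs are not induced, although they equal $dx_1^2+dx_2^2$ modulo $\delta$. So the exponent $4$ in Proposition \ref{prop:local} cannot be replaced by $1$. We do not know the least possible exponent.
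\end{enumerate}

\subsection{A flat singularity and a dense null foliation}

Put $r^2=x^2+y^2$ and $g=\exp(-1/r^2)\,dx^2+\exp(-4/r^2)\,dy^2$. This metric degenerates only at the origin. Its Taylor series there is zero, so it is formally induced. But $\p_yE/\sqrt\lambda$ is unbounded, so by \eqref{eq:obstruction} no $C^2$ map induces it. Analyticity therefore cannot be omitted from the last assertion of Theorem B.

Finally, let $g=(dx-\alpha\,dy)^2$ on $\R^2/\mathbb Z^2$, with $\alpha$ irrational. It is induced near every point. A global realization would be constant along a dense line, hence constant, which is impossible. Here the whole torus is a single null class. So null classes cannot be replaced by points in Theorem A. The same example shows that Theorem C fails without finite type, and that Theorem D fails if null arcs are allowed.

\end{document}
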